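# Nonlinear stability and the turning-point principle for gaseous stars with arbitrary entropy profile

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lin, Wang and Zhu proved a linear stability criterion for smooth, strictly stratified non-isentropic stars, and a turning-point principle for small entropy profiles. We strengthen both results. First, a star with bounded nondecreasing entropy and positive definite radial form is nonlinearly orbitally stable under general three-dimensional perturbations, with a linear bound that is uniform in time. The entropy may have jumps and constant layers, and the perturbed flow may contain shocks. Second, the number of growing radial modes is a winding number of the mass–radius curve, with no smallness or monotonicity assumption on the entropy.

## 1. Introduction

### 1.1 Setting

The non-isentropic Euler–Poisson system in $\mathbb R^3$ is
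$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\quad 
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla P(S,\rho)=-\rho\nabla V_\rho,\quad 
\partial_tS+u\cdot\nabla S=0,
$$
where $V_\rho=-|x|^{-1}*\rho$. We assume throughout:

**(H)** $P\in C^1(\mathbb R\times(0,\infty))$, $P_\rho>0$, $P_S>0$ and $P(S,0+)=0$. There are $\gamma>1$ and $\gamma_1>6/5$ such that, locally uniformly in $S$,
$$
P_\rho\asymp\rho^{\gamma-1},\quad P_S\lesssim\rho^\gamma\quad(\rho\le1),\qquad P\gtrsim\rho^{\gamma_1}\quad(\rho\ge1).
$$

Let $e(S,\rho)=\int_0^\rho P(S,\tau)\tau^{-2}d\tau$. Define the specific volume $v(S,p)$ by $P(S,1/v)=p$, so that $v_p<0<v_S$. The energy of $z=(\rho,S,u)$ is
$$
E(z)=K(z)+\int\rho e-N(\rho),\qquad K(z)=\frac12\int\rho|u|^2,\qquad N(f)=\frac12\iint\frac{f(x)f(y)}{|x-y|}=\frac{\|\nabla V_f\|_2^2}{8\pi}.
$$

Prescribe the entropy as a locally bounded Borel function $\sigma(m)$ of the enclosed mass. In equilibrium, the enclosed volume $w=4\pi r^3/3$ and the pressure $q$ solve
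$$
w'=v(\sigma,q),\qquad q'=-\frac{m}{4\pi r^4},\qquad w(0)=0,\quad q(0)=\mu>0. \tag{1}
$$
The solution is a *star* if $q$ reaches zero at a finite mass $M$ and a finite radius $R$. We write $\rho_0,S_0,p_0,V_0$ for its density, entropy, pressure and potential, and $m_0(r)$ for its mass function. Outside $B_R$ we put $\rho_0=p_0=0$.

A linear radial perturbation $X=\delta w$ solves $(4\pi r^2)^{-2}X_{tt}=(X'/b)'+kX$, where
$$
b=-v_p(\sigma,q),\qquad k=\frac{m}{4\pi^2r^7}.
$$
The associated *radial form* and its domain are
$$
Q[X]=\int_0^M\Big(\frac{X'^2}{b}-kX^2\Big)dm,\qquad 
\mathcal X=\Big\{X:\ X(0)=0,\ \|X\|_{\mathcal X}^2:=\int_0^M\frac{X'^2}{b}<\infty\Big\}.
$$
The Morse index $n$ of $Q$ is the number of growing radial modes. We write $Q>0$ if $Q[X]>0$ for all nonzero $X\in\mathcal X$.

### 1.2 Previous results

For barotropic stars, Lin and Zeng [2] proved that the mass–radius curve determines $n$. Nonlinear stability was proved by Rein [3] and Luo–Smoller [4] for global energy minimizers, and by Lin, Wang and Zhu [5] for nondegenerate linearly stable stars. For non-radial perturbations these results assume that a weak solution exists. Conditional nonlinear instability is proved by Lin and Wu [6].

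For non-isentropic stars, the best results I know are those of Lin, Wang and Zhu [1]. They are all linear.

* **[1, Theorem 1.1].** Suppose that $6/5<\gamma<2$, that $\rho_0$ is $C^2$ inside the star, and that $S_0'(r)>0$ on $(0,R)$. Under further regularity conditions there is no growing non-radial mode, and the number of growing radial modes is the index of a form $\mathcal Q_0$. Lemma 4 below identifies $\mathcal Q_0$ with $Q$.
* **[1, Theorem 1.2(ii)].** Suppose that $P=e^Sp(\rho)$ and $\sigma=\kappa\overline S$, with $\overline S\in C^4$, $\overline S'>0$ and $\kappa$ small. Suppose that the isentropic branch has a single simple mass maximum, has $(M/R)'>0$, and satisfies index and kernel hypotheses. Then $n$ changes from $0$ to $1$ at the mass maximum.

### 1.3 Nonlinear stability

Fix a star with nondecreasing $\sigma$, and fix any number $s_-\le\sigma(0+)$. A *state* is a triple $z=(\rho,S,u)$ with $\rho\ge0$, $S\ge s_-$ and $\int\rho(1+e+|u|^2)<\infty$. Write $z\preceq\tilde z$ if
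$$
E(z)\le E(\tilde z)\quad\text{and}\quad\int\rho\,\chi(S)\ge\int\tilde\rho\,\chi(\tilde S)\ \text{ for all bounded continuous nondecreasing }\chi. \tag{2}
$$
Taking $\chi=\pm1$ shows that the two masses are then equal.

An *admissible solution* on $[0,T)$, $T\le\infty$, is a distributional solution $z(t)$ of the mass and momentum equations such that:

* $\rho(t)$ is weakly continuous and has constant mass;
* the internal energy is locally bounded in time;
* $z(t)\preceq z(0)$ for a.e. $t$.

The entropy condition in (2) is the integrated form of the renormalized entropy inequality of [7]. It allows shocks across which the entropy of fluid particles increases. It also propagates the bound $S\ge s_-$.

To define the distance, express the equilibrium entropy as a function of pressure and extend it:
$$
\Sigma(q(m))=\sigma(m)\quad(0<m<M),\qquad \Sigma(p)=\max\{s_-,\ \sigma(0+)-(p-\mu)\}\quad(p\ge\mu).
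$$
Put
$$
\bar v(p)=v(\Sigma(p),p),\qquad g(S)=\int_0^\infty\big(\bar v(p)-v(S,p)\big)_+dp,\qquad U=V_0(R)-V_0 .
$$
Writing $z_a=z(\cdot+a)$, set
$$
\mathcal D(\rho,S)=\int D\,dx,\qquad D=\rho\big(e(S,\rho)+g(S)-U\big)+p_0,\qquad d(z)=K(z)+\inf_{a\in\mathbb R^3}\mathcal D(z_a).
$$
We show in Section 3 that $D\ge0$. We also show that, for $\mathcal D\le1$ and $r<R$,
$$
\|\rho-\rho_0\|_1^2+\|\nabla V_\rho-\nabla V_0\|_2^2\le C\mathcal D,\qquad 
\Big(\int_{B_r}\rho\min\{1,|S-S_0|\}\Big)^2\le C_r\mathcal D. \tag{3}
$$
Conversely, $\mathcal D\le C\big(\|\rho-\rho_0\|_1+\int\rho_0|S-S_0|\big)$ when $\rho$ and $S$ lie in a fixed bounded range.

**Theorem 1.** *Let a star have nondecreasing entropy and $Q>0$. There are $\delta,C>0$, depending only on $P$, the star and $s_-$, such that every admissible solution with $d(z(0))<\delta$ satisfies*
$$
d(z(t))\le C\,d(z(0))\qquad\text{for a.e. }t\in[0,T).
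$$

The perturbation need not be symmetric, bounded or compactly supported. It may change the total mass and the entropy distribution. As in [3–5], the theorem applies to solutions for as long as they exist; global existence is not asserted.

Thus, under the growth condition in (H), the spectral stability in [1, Theorem 1.1] becomes nonlinear stability whenever $\mathcal Q_0$ has no kernel. Smoothness and strict stratification are no longer needed.

The estimate also sharpens [5] for constant entropy. The quantitative bound there contains an extra term $|\Delta M|^\theta$, $1<\theta<2$, where $\Delta M$ is the mass perturbation. The non-radial theorem there also assumes that the distance is continuous in time.

The hypotheses are close to necessary. If $n>0$, there is a growing mode. If a sufficiently regular $S_0$ decreases on a layer, there is exponential growth by [1, Theorem 1.3]. Finally, $Q\ge0$ is not enough, as the unstable $\gamma=4/3$ polytrope shows [8].

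### 1.4 The turning-point principle

**Theorem 2.** *Let $\sigma:[0,\infty)\to\mathbb R$ be locally bounded and Borel. Let $I$ be an interval such that, for each $\mu\in I$, (1) defines a star and $\sigma$ is $C^1$ near $M(\mu)$.*

*(a) The functions $M,R$ are $C^1$ on $I$, and $(M',R')$ never vanishes. The vector $(M',-R')$ has a continuous argument $\vartheta:I\to(-\pi/2,\infty)$ such that*
$$
n(\mu)=\#\{j\in\mathbb Z_{\ge0}:\ (j+\tfrac12)\pi<\vartheta(\mu)\}.
$$
*The kernel of $Q$ is one-dimensional if $M'(\mu)=0$, and trivial otherwise.*

*(b) Suppose that $\sigma$ is bounded and $C^1$ on $(0,\infty)$. Suppose that, for some $c>0$, $\Gamma:=\rho P_\rho/P\ge\frac43+c$ for all small $\rho$, uniformly on the range of $\sigma$. Then one may take $I=(0,\infty)$, and $\vartheta$ is the branch with $|\vartheta|<\pi/2$ for small $\mu$.*

So $n$ increases by one at a mass extremum where the curve $(R,M)$ turns counterclockwise, and decreases by one where it turns clockwise. The extrema need not be simple.

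In particular, suppose that $M'$ has a single zero, where it changes from positive to negative, and that one star to the left of this zero is stable. Then $n=0$ for $M'\ge0$ and $n=1$ for $M'<0$. This is the conclusion of [1, Theorem 1.2(ii)], without smallness, monotonicity, factorized pressure or an isentropic comparison branch.

**Corollary 3.** *Let $\sigma$ be nondecreasing.*

*(a) In Theorem 2, stars with $\vartheta<\pi/2$ are nonlinearly stable, and stars with $\vartheta>\pi/2$ have a growing mode. In case (b), every star before the first critical point of $M$ is nonlinearly stable.*

*(b) Every star in which $\Gamma>4/3$ is nonlinearly stable. This covers every star of the ideal gas $P=e^S\rho^\gamma$, $\gamma>4/3$, with bounded nondecreasing entropy.*

The corollary follows from the two theorems and identity (5) below.

**Origins of the methods.** The density $D$ is a form of the available potential energy of Andrews [9]; see also [10]. Rearrangements are used for the stability of galaxies in [11]. We use the quantitative Riesz inequality of Yan and Yao [12]. Reading stability from the mass–radius curve by an oscillation argument is a classical idea in astrophysics [13, 14]; for rigorous barotropic versions see [2, 15].

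The main new steps are Lemma 5 and Proposition 7. They give nonlinear coercivity from $Q>0$ without differentiating $\sigma$.

## 2. The radial form

By (H), for bounded $S$ and $p$,
$$
v\asymp p^{-1/\gamma},\qquad -v_p\asymp p^{-1-1/\gamma},\qquad v_S\lesssim p^{-1/\gamma}.
$$
Hence every star satisfies, on $(0,M)$,
$$
r\asymp m^{1/3},\quad -q'\asymp m^{-1/3},\quad k\asymp m^{-4/3},\quad \rho_0\asymp(M-m)^{1/\gamma},\quad b\asymp(M-m)^{-1-1/\gamma}. \tag{4}
$$
By Cauchy–Schwarz,
$$
X(m)^2\le\|X\|_{\mathcal X}^2\int_0^mb\le C\frac{m}{\rho_0}\|X\|^2_{\mathcal X}.
$$
Since $km/\rho_0$ is integrable, dominated convergence shows that $\int kX^2$ is a compact form on $\mathcal X$. Since $\int_0^Mb=\infty$, the functional $f\mapsto\int f$ is unbounded on $L^2(dm/b)$, so $C_c^1(0,M)$ is dense in $\mathcal X$. Density and the last bound give $\rho_0X^2\to0$ as $m\to M$, for every $X\in\mathcal X$.

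Use $w$ as the variable and note that $k=-4q'/(3w)$. One integration by parts gives the classical identity
$$
Q[X]=\int p_0\Big[\big(\Gamma-\tfrac43\big)X_w^2+\tfrac43\big(X_w-X/w\big)^2\Big]dw. \tag{5}
$$
It extends from $C_c^1$ to $\mathcal X$ by Hardy's inequality. Thus $\Gamma>4/3$ implies $Q>0$.

The next lemma is needed only for comparison with [1]. In the setting of [1, Theorem 1.1], positive weights $\Psi''$ and $\mathfrak G$ are determined by $\rho_0\Psi''\nabla\rho_0=\nabla p_0$ and $\Psi''+\mathfrak G=P_\rho/\rho_0$. The space $\mathsf H_0$ consists of radial $\eta$ of zero mass with $\|\eta\|^2=\int\Psi''\eta^2<\infty$. With $I_\eta(r)=\int_{B_r}\eta$,
$$
\mathcal Q_0[\eta]=\|\eta\|^2+\int\mathfrak G\,|\eta-T\eta|^2-2N(\eta),\qquad T\eta=\frac{\partial_r\rho_0}{4\pi r^2\rho_0}I_\eta .
$$

**Lemma 4.** *In that setting, $\eta\mapsto X=-I_\eta/\rho_0$ is an isomorphism $\mathsf H_0\to\mathcal X$, and $\mathcal Q_0[\eta]=Q[X]$.*

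*Proof.* Take $X\in C_c^1(0,M)$. The corresponding $\eta$ are dense in $\mathsf H_0$. With primes denoting $d/dm$, we have $\eta=-\rho_0(\rho_0X)'$ and $\eta-T\eta=-\rho_0^2X'$. The first two terms of $\mathcal Q_0$ therefore sum to
$$
\int\Big(\frac{X'^2}b+q'(\rho_0X^2)'\Big)dm=Q[X]+\int\frac{\rho_0X^2}{4\pi r^4}dm=Q[X]+2N(\eta).
$$
Here we used $q''=-1/(4\pi r^4)+k/\rho_0$. This proves the identity, and also $\|\eta\|\lesssim\|X\|_{\mathcal X}$.

By [1, Lemma 5.2], $\mathcal Q_0$ is bounded and $\int I_\eta^2(r^2\rho_0)^{-1}dr\lesssim\|\eta\|^2$. The latter integral is comparable to $\int kX^2dm$. Hence $\|X\|_{\mathcal X}\lesssim\|\eta\|$. ∎

## 3. The relative energy

In Sections 3–5, $\sigma$ is nondecreasing. Then $\Sigma$ is nonincreasing and is continuous at $\mu$. The function $\bar v$ decreases strictly from $\infty$ to $0$, and $\rho_0$ decreases from its central value $\rho_c$.

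The function $g$ is Lipschitz and nonincreasing on $[s_-,\infty)$, and it vanishes for $S\ge\sigma(M-)$. Put $s_+=\sigma(M-)+1$ and $J=[s_-,s_+]$. Replacing $S$ by $\min\{S,s_+\}$ does not increase $D$.

### 3.1 Positivity

Let $H(S,p)=\int_0^pv(S,t)\,dt$ and $G(p)=\int_0^p\bar v$. The function $H(S,\cdot)$ is concave. At $p=P(S,\rho)$ it has value $e+p/\rho$ and slope $1/\rho$. Hence
$$
e(S,\rho)+p/\rho\ge H(S,p)\qquad(p\ge0). \tag{6}
$$
The definition of $g$ gives
$$
B(S,p):=H(S,p)+g(S)-G(p)=\int_0^p\big(v(S,\cdot)-\bar v\big)_++\int_p^\infty\big(\bar v-v(S,\cdot)\big)_+\ge0, \tag{7}
$$
with equality when $S=\Sigma(p)$.

By (1), $G(p_0)$ and $U$ have the same derivative in $B_R$, and both vanish at $r=R$. So $G(p_0)=U_+$, and
$$
D=\big[\rho e+p_0-\rho H(S,p_0)\big]+\rho B(S,p_0)+\rho\,(-U)_+ . \tag{8}
$$
All three terms are nonnegative and vanish at the star. For bounded $\rho,S$ we have $|\partial_\rho D|\le C$ and $|\partial_SD|\le C\rho$. This gives the upper bound stated after (3).

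### 3.2 Control of the density

Let $\Psi(\lambda)=\sup_{p\ge0}(\lambda G(p)-p)$. For $\lambda>0$ the maximizer $p_\lambda>0$ is unique, and it is characterized by $\bar v(p_\lambda+)\le1/\lambda\le\bar v(p_\lambda-)$. Thus $h(\lambda):=\Psi'(\lambda)=G(p_\lambda)$ is positive, continuous and nondecreasing. It has three further properties:

* $h(\rho_0)=U$ in $B_R$, and $\Psi(\rho_0)=\rho_0U-p_0$ everywhere.
* $h(\lambda)=U(0)$ only for $\lambda=\rho_c$, because $\bar v$ is continuous at $\mu$.
* For large $\lambda$, $h(\lambda)\ge P(s_-,\lambda)/\lambda\gtrsim\lambda^{1/5}$.

By (6) and (7), $\rho(e+g)\ge\Psi(\rho)$. Therefore $D\ge\int_{\rho_0}^\rho(h(\lambda)-U)\,d\lambda$. Set
$$
\eta=\rho-\rho_0,\qquad\Omega_\lambda=\{\rho>\lambda\}\,\triangle\,\{\rho_0>\lambda\},\qquad W_\lambda=|h(\lambda)-U|,\qquad j(\lambda)=\int_{\Omega_\lambda}W_\lambda .
$$
Then
$$
|\eta|=\int_0^\infty1_{\Omega_\lambda}\,d\lambda,\qquad\int_0^\infty j(\lambda)\,d\lambda\le\mathcal D. \tag{9}
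$$

**Lemma 5.** *There are $\tau_0,C>0$ and a function $\omega$ with $\omega(0+)=0$ such that every state satisfies the following. For $r\ge0$ and $0<\tau\le\tau_0$,*
$$
\int_{|x|>r}|\eta|\le\frac{\mathcal D}\tau+C\tau\,\big|\{\lambda>0:h(\lambda)<U(r)+\tau\}\big|. \tag{10}
$$
*For $0<\ell\le1$,*
$$
\iint_{|x-y|<\ell}\frac{|\eta(x)||\eta(y)|}{|x-y|}\le\omega(\ell)\,\mathcal D+C\mathcal D^{5/3}. \tag{11}
$$
*Consequently $\|\eta\|_1^2+N(\eta)\le C\mathcal D$ when $\mathcal D\le1$. When $\mathcal D$ is sufficiently small,*
$$
N(\eta)\le\tfrac12\mathcal D+C\|\eta\|_1^2. \tag{12}
$$

*Proof.* Define $a=a_\lambda\in[0,R)$ by $U(a)=\min\{h(\lambda),U(0)\}$. We have $-U'(r)\ge cr$ on $(0,2R]$, and $U\le-M/(2R)$ for $r\ge2R$. Hence, uniformly in $\lambda$,
$$
W_\lambda(x)\ge c\min\{1,\big||x|^2-a^2\big|\}. \tag{13}
$$
So $|\{W_\lambda<\tau\}|\le C\tau$ for small $\tau$. This set does not meet $\{|x|>r\}$ if $h(\lambda)\ge U(r)+\tau$. Also $|\Omega_\lambda\cap\{W_\lambda\ge\tau\}|\le j(\lambda)/\tau$. Integrating in $\lambda$ proves (10).

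For (11), put $\|\psi\|_\ell^2=\int(|\nabla\psi|^2+\ell^{-2}\psi^2)$. We claim that, for all $\psi\in C_c^\infty(\mathbb R^3)$,
$$
\int(|\psi|-W_\lambda)_+\le\kappa(\lambda,\ell)\,\|\psi\|_\ell^2, \tag{14}
$$
where $\kappa\le C$, and $\kappa(\lambda,\ell)\to0$ as $\ell\to0$ for each $\lambda\ne\rho_c$.

Suppose $a>0$, and let $A=\{||x|-a|<t\}$ with $0<t\le a/2$. On $A$ we have $W_\lambda\ge ca|r-a|$. Along each ray,
$$
\int_{a-t}^{a+t}(|\psi|-W_\lambda)_+r^2dr\le Ca\sup_{|r-a|<t}\psi^2\le Ca\int_{a-t}^{a+t}\big(t\psi_r^2+t^{-1}\psi^2\big)dr .
$$
Off $A$, use $(|\psi|-W)_+\le\psi^2/(4W)$. The left side of (14) is then at most
$$
C\int_A\Big(\frac ta|\nabla\psi|^2+\frac{\psi^2}{at}\Big)+\int_{A^c}\frac{\psi^2}{4W_\lambda}.
$$
We use this bound in three ways.

* Take $t=a/2$, or $A=\emptyset$ if $a=0$. Then $W_\lambda\ge c\min\{1,|x|^2\}$ off $A$, and Hardy's inequality gives $\kappa\le C$.
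* If $\lambda<\rho_c$, then $a>0$. For $\ell\le a/2$ take $t=\ell$. Then $W_\lambda\ge ca\ell$ off $A$, so $\kappa\le C\ell/a$.
* If $\lambda>\rho_c$, then $W_\lambda\ge h(\lambda)-U(0)>0$, so $\kappa\le\ell^2/(h(\lambda)-U(0))$.

Taking $\kappa$ to be the least applicable bound proves the claim.

Apply (14) to $s\psi$ with $s>0$. This gives $s\int_{\Omega_\lambda}|\psi|\le j(\lambda)+\kappa s^2\|\psi\|_\ell^2$. Optimizing in $s$ gives $\|1_{\Omega_\lambda}\|_*\le2\sqrt{\kappa j(\lambda)}$, where
$$
\|f\|_*^2=\iint\frac{e^{-|x-y|/\ell}}{4\pi|x-y|}f(x)f(y)
$$
is the norm dual to $\|\cdot\|_\ell$.

Fix $\Lambda>\rho_c$ such that $W_\lambda\ge c\lambda^{1/5}$ for $\lambda\ge\Lambda$. Then $|\eta|=\int_0^\Lambda1_{\Omega_\lambda}d\lambda+(\rho-\Lambda)_+$. By Minkowski, Cauchy–Schwarz and (9),
$$
\Big\|\int_0^\Lambda1_{\Omega_\lambda}d\lambda\Big\|_*^2\le4\mathcal D\int_0^\Lambda\kappa(\lambda,\ell)\,d\lambda .
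$$
The last integral tends to $0$ with $\ell$, by dominated convergence. By (9), $\int(\rho-\Lambda)_+^{6/5}\le C\mathcal D$. The Hardy–Littlewood–Sobolev inequality then gives $\|(\rho-\Lambda)_+\|_*^2\le C\mathcal D^{5/3}$. This proves (11).

Finally, (10) with $r=0$ and $\tau=\tau_0\sqrt{\mathcal D}$ bounds $\|\eta\|_1$. The quantity $2N(\eta)$ is at most the left side of (11) plus $\|\eta\|_1^2/\ell$. Fixing a small $\ell$ gives the remaining assertions. ∎

### 3.3 Control of the entropy

The *entropy distribution* of $(\rho,S)$ is the image of $\rho\,dx$ under $S$. Its *profile* $\tilde\sigma$ is the nondecreasing function on $(0,\int\rho)$ with that distribution under Lebesgue measure.

**Lemma 6.** *Fix $m_2\in(0,M)$ and let $r_2=r(m_2)$. If $S$ takes values in $J$ and $\mathcal D\le1$, then*
$$
\int_{B_{r_2}}\min\{\rho,\rho_0\}\,|S-S_0|\le C_{m_2}\sqrt{\mathcal D}.
$$
*If also $\int\rho\ge m_2$, then $\int_0^{m_2}|\tilde\sigma-\sigma|\,dm\le C_{m_2}\sqrt{\mathcal D}$.*

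*Proof.* For $s\in J$ let $\Pi(s)=|\{p>0:\Sigma(p)>s\}|$. This function is bounded. By (7) and Fubini's theorem,
$$
B(S,p)=\int_J\big|1_{S\le s}-1_{\Sigma(p)\le s}\big|\,\Big|\int_{\Pi(s)}^pv_S(s,t)\,dt\Big|\,ds .
$$
Let $p_2=q(m_2)$, and define
$$
Z_s=\big\{x\in B_R:\ 1_{S\le s}\ne1_{S_0\le s},\ \max\{p_0(x),\Pi(s)\}\ge p_2\big\},\qquad \zeta(s)=\int_{Z_s}\min\{\rho,\rho_0\}.
$$
For $x\in Z_s$, at least half of the interval between $p_0(x)$ and $\Pi(s)$ lies above $p_2/2$, where $v_S\ge c$. So the inner integral has modulus at least $c|p_0(x)-\Pi(s)|$.

Since $-q'\ge c$, the set $\{|p_0-\Pi(s)|<\tau\}$ has $\rho_0$-mass at most $C\tau$. Thus (8) gives $\int_J\zeta\le C(\mathcal D/\tau+\tau)$ for every $\tau>0$, and hence $\int_J\zeta\le C\sqrt{\mathcal D}$. The first assertion follows, because $p_0\ge p_2$ on $B_{r_2}$.

Let $F(s)=\int_{\{S\le s\}}\rho$ and $F_0(s)=\int_{\{S_0\le s\}}\rho_0$. If $\Pi(s)\ge p_2$, then $|F-F_0|\le\zeta+\|\eta\|_1$. If $\Pi(s)<p_2$, then $S_0\le s$ on $B_{r_2}$, so $F_0\ge m_2$ and $F\ge m_2-\zeta-\|\eta\|_1$. Therefore
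$$
\int_0^{m_2}|\tilde\sigma-\sigma|=\int_J\big|\min\{F,m_2\}-\min\{F_0,m_2\}\big|\,ds\le\int_J\big(\zeta+\|\eta\|_1\big)ds\le C\sqrt{\mathcal D}.\qquad∎
$$

Lemmas 5 and 6, applied to $(\rho,\min\{S,s_+\})$, prove (3).

## 4. Radial coercivity

**Proposition 7.** *Assume $Q>0$. There are $c,C,\varepsilon_0>0$ with the following property. Let $(\rho,S)$ and $(\tilde\rho,\tilde S)$ have entropies in $J$ and the same entropy distribution. Suppose that $\rho$ is radial and nonincreasing, that $S$ is radial and nondecreasing, and that $\mathcal D(\rho,S)\le\varepsilon_0$. Then*
$$
N(\rho-\rho_0)\le(1-c)\,\mathcal D(\rho,S)+C\,\mathcal D(\tilde\rho,\tilde S).
$$

*Proof.* Otherwise there are such pairs with $\varepsilon_i^2:=\mathcal D(\rho_i,S_i)\to0$ and
$$
N(\rho_i-\rho_0)>(1-1/i)\,\varepsilon_i^2+i\,\mathcal D(\tilde\rho_i,\tilde S_i). \tag{15}
$$
By Lemma 5, $\varepsilon_i>0$ and $\mathcal D(\tilde\rho_i,\tilde S_i)=o(\varepsilon_i^2)$. Let $M_i$ and $\sigma_i$ be the common mass and profile. Lemmas 5 and 6, applied to $(\tilde\rho_i,\tilde S_i)$, give
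$$
|M_i-M|+\int_0^{m_2}|\sigma_i-\sigma|=o(\varepsilon_i)\qquad\text{for each }m_2<M. \tag{16}
$$
We construct a nonzero $X\in\mathcal X$ with $Q[X]\le0$.

**Step 1: the limiting mass perturbation.** Let $y_i(r)=\varepsilon_i^{-1}\int_{B_r}(\rho_i-\rho_0)$. By Lemma 5, $y_i$ is a difference of two uniformly bounded nondecreasing functions. By Helly's theorem we may assume that both converge pointwise. Write $y=\lim y_i$.

We have $2N(\rho_i-\rho_0)=\varepsilon_i^2\int_0^\infty y_i^2r^{-2}dr$. Applying the same formula to $(\rho_i-\rho_0)1_{B_{\ell/2}}$ and using (11) gives
$$
\limsup_i\int_0^{\ell/2}y_i^2r^{-2}dr\le\omega(\ell).
$$
Dominated convergence applies on $(\ell/2,\infty)$. So (15) yields
$$
2\le\int_0^\infty y^2r^{-2}dr<\infty. \tag{17}
$$

Call $m\in(0,M)$ *good* if $\sigma$ is continuous at $m$ and both monotone limits are continuous at $r(m)$. All but countably many $m$ are good.

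By (16), and (10) with $\tau=t\varepsilon_i$,
$$
|y(r)|\le t^{-1}+Ct\,|\{\lambda>0:h(\lambda)\le U(r)\}|\qquad\text{for all }t>0.
$$
The measure on the right is $0$ for $r\ge R$, and equals $\rho_0(r)$ at good points. Hence
$$
y=0\ \text{ on }[R,\infty),\qquad y^2\le C\rho_0\ \text{ at good points}. \tag{18}
$$

**Step 2: the limiting displacement.** Let $w_i(m)$ and $r_i(m)$ be the volume and radius of the centred ball of $\rho_i$-mass $m$. Then
$$
w_i(m)=w\big(m-\varepsilon_iy_i(r_i(m))\big).
$$
So $X_i=(w_i-w)/\varepsilon_i$ is uniformly bounded on each compact subset of $(0,M)$, for large $i$. At every good point, $y_i(r_i(m))\to y(r(m))$, and therefore
$$
X_i(m)\to X(m):=-y(r(m))/\rho_0(r(m)).
$$
By (17), (18) and $dm=4\pi r^2\rho_0\,dr$,
$$
\int_0^M\frac{\rho_0X^2}{4\pi r^4}dm\ge2,\qquad\int_0^MkX^2dm\le C\int_0^R\frac{y^2}{r^2\rho_0}dr<\infty,\qquad\rho_0X^2\le C. \tag{19}
$$

**Step 3: a lower bound for the relative energy.** Let $\hat U$ and $\hat p$ denote $U$ and $p_0$ as functions of enclosed volume. The function $\hat U'$ is locally Lipschitz on $(0,\infty)$. At good points,
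$$
\hat U'(w)=q',\qquad\hat U''(w)=k-\frac{\rho_0}{4\pi r^4},\qquad\hat p'(w)=\rho_0q'. \tag{20}
$$
Fix good points $m_1<m_2$ and a test function $Y\in C_c^1(m_1,m_2)$. Since $D\ge0$, we may keep only the shell $r_i(m_1)<|x|<r_i(m_2)$:
$$
\varepsilon_i^2\ge\int_{m_1}^{m_2}\Big[e(\sigma_i,1/w_i')+g(\sigma_i)-\hat U(w_i)+\hat p(w_i)w_i'\Big]dm .
$$
Apply (6) with $p=q+\varepsilon_iY$, and (7) with $p=q$. Since $G(q)=\hat U(w)$, we get $\varepsilon_i^2\ge T_i+T_i'$, where
$$
T_i=\int_{m_1}^{m_2}\big[H(\sigma_i,q+\varepsilon_iY)-H(\sigma_i,q)-\varepsilon_iYw_i'\big],\qquad 
T_i'=\int_{m_1}^{m_2}\big[\hat U(w)-\hat U(w_i)+(\hat p(w_i)-q)w_i'\big].
$$

We have $w_i'=v(\sigma,q)+\varepsilon_iX_i'$. Taylor's formula and integration by parts give
$$
T_i=\varepsilon_i\int Y\big(v(\sigma_i,q)-v(\sigma,q)\big)+\varepsilon_i^2\int\Big(Y'X_i+\tfrac12v_p(\sigma_i,q)Y^2\Big)+o(\varepsilon_i^2).
$$
By (16), $T_i/\varepsilon_i^2\to\int(Y'X-\tfrac12bY^2)$.

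To treat $T_i'$, put $\Theta_i(m)=\int_{w(m)}^{w_i(m)}(\hat p(\xi)-q(m))\,d\xi$. Then $\Theta_i\le0$, because $\hat p$ decreases and $\hat p(w)=q$. Moreover,
$$
\frac{d\Theta_i}{dm}=(\hat p(w_i)-q)w_i'-q'(w_i-w).
$$
It follows that
$$
T_i'\ge\Theta_i(m_2)-\int_{m_1}^{m_2}\big[\hat U(w_i)-\hat U(w)-\hat U'(w)(w_i-w)\big]dm .
$$
Divide by $\varepsilon_i^2$ and use (20) and dominated convergence. Combining the two limits, we obtain
$$
\int(2Y'X-bY^2)+\int_{m_1}^{m_2}\Big(\frac{\rho_0}{4\pi r^4}-k\Big)X^2\le2+\big(|q'|\rho_0X^2\big)(m_2).
$$
Take the supremum over $Y$. This shows that $X\in H^1(m_1,m_2)$ and
$$
\int_{m_1}^{m_2}\Big(\frac{X'^2}b-kX^2+\frac{\rho_0X^2}{4\pi r^4}\Big)dm\le2+\big(|q'|\rho_0X^2\big)(m_2). \tag{21}
$$

**Step 4: the endpoints.** By (19) and (21), $\int_0^MX'^2/b<\infty$. In particular, the continuous representative of $X$ has a limit at $0$. This limit is zero, because $kX^2$ is integrable and $k$ is not. So $X\in\mathcal X$, and Section 2 gives $\rho_0X^2\to0$ at $M$.

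In (21), let $m_1\to0$ and $m_2\to M$ through good points at which $X$ agrees with its continuous representative. Then
$$
Q[X]+\int_0^M\frac{\rho_0X^2}{4\pi r^4}dm\le2 .
$$
By (19), $X\ne0$ and $Q[X]\le0$. This contradicts $Q>0$. ∎

## 5. Proof of Theorem 1

Let $f^*$ denote the symmetric decreasing rearrangement of $f$. We use the Hardy–Littlewood and Riesz rearrangement inequalities, and the following case of [12, Theorem 1.1].

**Yan–Yao inequality.** *If $0\le f\in L^1\cap L^\infty(\mathbb R^3)$, $f\ne0$, and $\operatorname{supp}f^*\subset B_L$, then, with an absolute constant $c>0$,*
$$
N(f^*)-N(f)\ge cL^{-3}\|f\|_1^{2/3}\|f\|_\infty^{-2/3}\inf_a\|f(\cdot+a)-f^*\|_1^2 .
$$

**Proposition 8.** *Assume $Q>0$. There are $\delta_0,C>0$ such that the following holds. Suppose that $z\preceq\tilde z$, that $K(\tilde z)+\mathcal D(\tilde z)<\varepsilon\le\delta_0$, and that $N(\rho-\rho_0)\le\delta_0$. Then, for some $a\in\mathbb R^3$,*
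$$
K(z)+\mathcal D(z_a)+N(\rho_a-\rho_0)\le C\varepsilon .
$$

*Proof.* Expanding $N$ around $\rho_0$ gives
$$
\mathcal F(z):=K(z)+\mathcal D(z)-N(\rho-\rho_0)=E(z)+\int\rho\Big(g(S)+\frac MR\Big)+C_0,
$$
where $C_0$ depends only on the star. So $\mathcal F$ is translation invariant. By (2), the quantity $\Delta:=\int\tilde\rho g(\tilde S)-\int\rho g(S)$ is nonnegative, and
$$
\mathcal F(z)+\Delta\le\mathcal F(\tilde z)\le\varepsilon. \tag{22}
$$
In particular, $\mathcal D(z)+\Delta\le2\delta_0$.

**Step 1: symmetrization.** Let $\tilde\sigma$ be the profile of $(\tilde\rho,\min\{\tilde S,s_+\})$. Define
$$
S^\#(x)=\tilde\sigma\Big(\int_{B_{|x|}}\rho^*\Big),\qquad z^\#=(\rho^*,S^\#,0).
$$
Thus $z^\#$ combines the rearranged density of $z$ with the entropy distribution of $\tilde z$, truncated at $s_+$. We claim that
$$
\int\rho^*e(S^\#,\rho^*)\le\int\rho\,e(S,\rho). \tag{23}
$$
Write $e(S,\rho)=e(s_-,\rho)+\int_{s_-}^\infty1_{S>s}\,e_S(s,\rho)\,ds$. Since $P_S>0$, the function $e_S(s,\cdot)$ is positive and increasing. The distribution of $\rho$ under $\rho\,dx$ equals that of $\rho^*$ under $\rho^*dx$.

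By (2), the $\rho$-mass of $\{S>s\}$ is at least the $\rho^*$-mass of $\{S^\#>s\}$. The latter set is the exterior of a ball, so it carries the smallest values of $\rho^*$. Hence, for every $s$,
$$
\int_{\{S^\#>s\}}\rho^*e_S(s,\rho^*)\le\int_{\{S>s\}}\rho\,e_S(s,\rho).
$$
Integrating in $s$ proves (23).

We also have $\int\rho^*g(S^\#)=\int\rho g(S)+\Delta$. Since $U+M/R$ is positive and symmetric decreasing, $\int\rho^*U\ge\int\rho U$. Together with (22) and (23), these give
$$
\mathcal D(z^\#)\le\mathcal D(z)+\Delta\le2\delta_0,\qquad\mathcal F(z^\#)+N(\rho^*)-N(\rho)\le\varepsilon .
$$
For small $\delta_0$, Proposition 7 gives $\mathcal F(z^\#)\ge c\mathcal D(z^\#)-C\varepsilon$. By Riesz's inequality and Lemma 5,
$$
0\le N(\rho^*)-N(\rho)\le C\varepsilon,\qquad\|\rho^*-\rho_0\|_1\le C\sqrt\varepsilon. \tag{24}
$$

**Step 2: the translation.** Let $\lambda_0=\rho^*(2R)$ and $f=\min\{(\rho-\lambda_0)_+,\rho_c\}$. Both $f$ and $\rho-f$ are nondecreasing functions of $\rho$, so $\rho^*=f^*+(\rho-f)^*$. Expand $N(f+(\rho-f))$ and apply Riesz's inequality to the terms containing $\rho-f$. This gives
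$$
N(f^*)-N(f)\le N(\rho^*)-N(\rho)\le C\varepsilon .
$$
Since $7\lambda_0|B_R|\le\int_{|x|>R}\rho^*$, we also have
$$
\|\rho-f\|_1=\|\rho^*-f^*\|_1\le\lambda_0|B_R|+\int_{|x|>R}\rho^*+\int(\rho^*-\rho_c)_+\le3\|\rho^*-\rho_0\|_1 .
$$
Now $f\le\rho_c$, $\operatorname{supp}f^*\subset B_{3R}$, and $\|f\|_1\ge M/2$ for small $\delta_0$. The Yan–Yao inequality and (24) provide $a$ with
$$
\|\rho_a-\rho_0\|_1\le C\sqrt\varepsilon .
$$

**Step 3: conclusion.** By Lemma 5, $\|\rho-\rho_0\|_1\le C\sqrt{\delta_0}$. Since $U$ is bounded,
$$
\mathcal D(z_a)=\mathcal D(z)+\int(\rho-\rho_a)U\le C\sqrt{\delta_0}.
$$
So (12) applies to $z_a$ and gives $N(\rho_a-\rho_0)\le\frac12\mathcal D(z_a)+C\varepsilon$. On the other hand, (22) gives
$$
K(z)+\mathcal D(z_a)\le\varepsilon+N(\rho_a-\rho_0).
$$
These two inequalities prove the proposition. ∎

*Proof of Theorem 1.* We first show that $t\mapsto\rho(t)$ is continuous in the norm $\sqrt N$. By (H), $\rho(t)$ is locally bounded in $L^1\cap L^{\gamma_1}$. Weak continuity and constant mass imply continuity against all bounded continuous test functions.

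Split the Newton kernel into $\min\{|x|^{-1},L\}$ and a remainder. The contribution of the first part to $N(\rho(t)-\rho(s))$ tends to $0$ as $s\to t$. The remainder tends to $0$ as $L\to\infty$ in every $L^\theta$ with $1\le\theta<3$. Since $\gamma_1>6/5$, Young's inequality makes its contribution small, locally uniformly in time. This proves the continuity.

Hence $\nu(t)=\inf_aN(\rho(t)_a-\rho_0)$ is continuous. Take any $\varepsilon\in(d(z(0)),\delta)$, with $\delta\le\min\{1,\delta_0\}$. By Lemma 5, $\nu(0)\le C\varepsilon$.

The relation $\preceq$ is unchanged when either state is translated. So Proposition 8 gives
$$
d(z(t))+\nu(t)\le C\varepsilon\qquad\text{for a.e. }t\text{ with }\nu(t)<\delta_0 .
$$
Choose $\delta$ with $C\delta<\delta_0/2$. By continuity, $\nu$ never reaches $\delta_0$. Letting $\varepsilon\downarrow d(z(0))$ finishes the proof. ∎

## 6. Proof of Theorem 2

In this section $\sigma$ need not be monotone.

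**Step 1: dependence on $\mu$.** Near $m=0$, system (1) is the fixed-point equation
$$
q(m)=\mu-c_*\int_0^mt\,\Big(\int_0^tv(\sigma,q)\Big)^{-4/3}dt,\qquad c_*=\frac{(4\pi/3)^{4/3}}{4\pi}.
$$
Near the constant function $\mu$, the right side is a $C^1$ map on $C[0,m_1]$ whose derivative in $q$ has norm $O(m_1^{2/3})$. So for small $m_1$ there is a unique solution, and it is $C^1$ in $\mu$. Standard theory for Carathéodory equations continues it while $q>0$.

The derivatives $X=\partial_\mu w$ and $Y=\partial_\mu q$ at fixed $m$ solve
$$
X'=-bY,\qquad Y'=kX,\qquad X(0)=0,\quad Y(0)=1. \tag{25}
$$
They have no common zero, and $X\asymp-m$ near $0$.

Near the surface, use the pressure $p\in[0,p_*]$ as independent variable:
$$
\frac{dm}{dp}=-\frac{4\pi r^4}m,\qquad\frac{dw}{dp}=-\frac{4\pi r^4}m\,v(\sigma(m),p).
$$
The right side is $C^1$ in $(m,w)$. It and its derivatives in $(m,w)$ are bounded by the integrable function $Cp^{-1/\gamma}$. So the solution is $C^1$ in $\mu$ with values in $C[0,p_*]$. In particular, $M$ and $R$ are $C^1$.

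Let $(\alpha,\beta)=\partial_\mu(m,w)$ at fixed $p$. The chain rule gives
$$
\alpha=Y/|q'|,\qquad\beta=X+v\alpha,\qquad(\alpha,\beta)|_{p=0}=(M',4\pi R^2R'). \tag{26}
$$
The pair $(\alpha,\beta)$ is a nonzero solution of a homogeneous linear system with integrable coefficients. Therefore $(M',R')\ne0$.

There are two cases at the surface.

* If $M'\ne0$, then $Y(M)\ne0$, and $X=\beta-v\alpha$ diverges with the sign opposite to that of $Y(M)$.
* If $M'=0$, then $\alpha=O(p)$, since the equation for $\alpha$ has bounded coefficients. So $X\to4\pi R^2R'\ne0$, and $Y(m)=-\int_m^MkX$.

In both cases $XY<0$ near $M$. Also $\|X\|_{\mathcal X}^2=\int bY^2$, so (4) shows that
$$
X\in\mathcal X\iff M'=0. \tag{27}
$$

**Step 2: the index counts zeros.** By (25), $XY$ changes from negative to positive at each zero of $Y$, and from positive to negative at each zero of $X$. It is negative near both endpoints. Hence $X$ and $Y$ have the same finite number $\nu$ of zeros in $(0,M)$. Let $x_1<\dots<x_\nu$ be the zeros of $X$, and put $x_0=0$. We show that $n=\nu$.

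Let $\varphi\in C_c^1(0,M)$ vanish at every $x_j$. Then $\varphi/X$ is bounded, and
$$
\frac{\varphi'^2}b-k\varphi^2=\frac1b\Big(\varphi'+\frac{bY\varphi}X\Big)^2-\Big(\frac{Y\varphi^2}X\Big)'.
$$
Integrating between the zeros gives $Q[\varphi]\ge0$. Since $C_c^1(0,M)$ is dense in $\mathcal X$, it follows that $n\le\nu$.

The functions $X1_{(x_{j-1},x_j)}$, $1\le j\le\nu$, span a $\nu$-dimensional space on which $Q$ vanishes. Suppose that $n<\nu$. Then some nonzero $\varphi$ in this space is $Q$-orthogonal to a maximal negative subspace. On the $Q$-orthogonal complement of that subspace, $Q\ge0$, so Cauchy–Schwarz gives $\varphi\in\ker Q$. But then $\varphi$ solves $(\varphi'/b)'+k\varphi=0$ and vanishes near $M$, which forces $\varphi=0$. Hence $n=\nu$.

The kernel of $Q$ consists of the solutions of this equation that lie in $\mathcal X$. Near $0$, a second solution is $X(m)\int_m^{m_1}bX^{-2}$, and its modulus is comparable to $1$. So only multiples of $X$ vanish at $0$. The statement about the kernel now follows from (27).

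**Step 3: the winding number.** Let $\chi(p)$ be a continuous cutoff equal to $1$ near $p=0$ and to $0$ for $p\ge p_*$. By (26), the path
$$
Z(m)=\big(Y,\,-X-\chi(q)\,v\alpha\big)
$$
is continuous and nonzero on $[0,M]$, and it depends continuously on $\mu$. Its endpoints are
$$
Z(0)=(1,0),\qquad Z(M)=\Big(\frac{MM'}{4\pi R^4},\,-4\pi R^2R'\Big).
$$
Follow the continuous argument of $Z$ starting from $0$, and let $\theta(\mu)$ be its value at $m=M$. Linear interpolation between cutoffs shows that $\theta$ does not depend on $\chi$. So $\theta$ is continuous on all of $I$.

The path meets the vertical axis exactly at the zeros of $Y$. There $Z=(0,-X)$ and $Y'=kX$, so every crossing is counterclockwise. If $Y(M)=0$, Step 1 shows that the path also reaches the axis counterclockwise at its endpoint. Consequently $\theta>-\pi/2$, and
$$
\nu=\#\{j\ge0:(j+\tfrac12)\pi<\theta\}.
$$

The vector $(M',-R')$ is obtained from $Z(M)$ by multiplying its coordinates by positive numbers. Let $\vartheta$ be its argument within $\pi/2$ of $\theta$. Then $\vartheta$ is continuous, and it compares with each odd multiple of $\pi/2$ exactly as $\theta$ does. This proves (a).

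**Step 4: proof of (b).** The assumption on $\Gamma$ forces $\gamma>4/3$. We show that the radius is finite by the argument of Ramming and Rein [16].

Suppose that $p_0(r)>0$ for all $r$, and put $y=p_0^{1-1/\gamma}$. Since $\sigma$ is bounded, $\rho_0\asymp y^{1/(\gamma-1)}$ and $-y'\asymp m_0/r^2$. Integrating from $r$ to $\infty$ gives $y(r)\ge c\,m_0(r)/r$. In particular, $c/r\le y\le C$ for $r\ge1$.

Since $y$ decreases, $m_0(r)\ge cr^3y^{1/(\gamma-1)}$. Hence $r^2y^{(2-\gamma)/(\gamma-1)}\le C$. This is impossible for large $r$, because $(2-\gamma)/(\gamma-1)<2$. So every $\mu>0$ gives a star.

For small $\mu$, the density is small throughout the star, so $\Gamma>4/3$. Then $Q>0$ by (5), and part (a) gives $|\vartheta|<\pi/2$. ∎
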